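\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Riemannian Uniqueness of Cao's Expanding Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$ and $0<\alpha<1$. We prove that Cao's soliton is the only complete expanding gradient Ricci soliton asymptotic to the $U(n)$-invariant K\"ahler cone of angle $2\pi\alpha$ on $\C^n$. The soliton is not assumed to be K\"ahler, and there is no hypothesis on its topology or on the sign of its curvature.
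\end{abstract}
\maketitle

\section{Introduction}

A complete connected Riemannian manifold $(M,g)$ with a function $f$ is an expanding gradient Ricci soliton, or \emph{expander}, if
\begin{equation}\label{eq:soliton}
\Ric+\tfrac12 g=\nabla^2 f .
\end{equation}
An asymptotically conical expander generates a Ricci flow which starts from its cone. Asking whether the cone determines the expander is therefore the self-similar case of the uniqueness problem for Ricci flow past a conical singularity.

We consider the K\"ahler cones on $\C^n\setminus\{0\}$ with potential $|z|^{2\alpha}$, where $0<\alpha<1$. Write the round metric of $S^{2n-1}$ as $\eta^2+g_T$, where $\eta$ is the standard contact form and $g_T$ is pulled back from $\mathbb{CP}^{n-1}$. Up to isometry, the cone metric is
\[
g_\alpha=dr^2+r^2(\alpha^2\eta^2+\alpha g_T).
\]
For each $\alpha$, Cao \cite{Cao} found a positively curved $U(n)$-invariant K\"ahler expander on $\C^n$ asymptotic to $g_\alpha$.

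\begin{definition}\label{def:conical}
A manifold $(M^{2n},g)$ is \emph{asymptotic to $g_\alpha$} if there is a diffeomorphism $\Theta$ from a region $\{r\geq r_0\}$ of the cone onto the complement of a relatively compact open subset of $M$ such that, as $r\to\infty$,
\[
|\Theta^*g-g_\alpha|_{g_\alpha}\to0,\qquad |\Rm_g|\circ\Theta=O(r^{-2}).
\]
\end{definition}

Both conditions hold if the blow-downs of $\Theta^*g$ converge to $g_\alpha$ in $C^2_{\mathrm{loc}}$. Chodosh and Fong \cite{CF} proved that an expander with this $C^2$ convergence is Cao's soliton, provided that it is K\"ahler, that $\Theta$ is holomorphic, and that the bisectional curvature is positive. We remove all three provisos when $n\geq3$.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $\alpha\in(0,1)$. Every expander $(M^{2n},g,f)$ asymptotic to $g_\alpha$ is isometric to Cao's soliton of cone angle $2\pi\alpha$. In particular, $M$ is diffeomorphic to $\R^{2n}$ and $g$ is K\"ahler and $U(n)$-invariant.
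\end{theorem}

The maximal scalar curvature of Cao's soliton is $n(1/\alpha-1)$, so the theorem includes solitons arbitrarily far from Euclidean space. Our argument does not cover $n=2$; see Section \ref{sec:further}.

The theorem of Chodosh and Fong has been extended within the K\"ahler category. Conlon, Deruelle and Sun \cite[Corollary B]{CDS}, building on \cite{CoD}, showed that a K\"ahler expander with quadratic curvature decay with derivatives is determined by its K\"ahler cone. L.~Chen \cite{LC} treated K\"ahler--Ricci flows out of such cones. In the Riemannian category, the uniqueness results of Chodosh \cite{Cho}, Deruelle \cite{Der} and Chan--Lavoyer--Lee \cite{CLL} compare expanders which all satisfy a curvature positivity condition.

For general cones the analogue of Theorem \ref{thm:main} is false. Angenent and Knopf \cite{AK} found cones with many expanders, and Bamler, Chen and Conlon \cite{BCC} found a non-K\"ahler expander with a K\"ahler cone. This contrasts with shrinking solitons, which inherit the K\"ahler property from their cones by a theorem of Kotschwar \cite{Kot}.

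The proof in \cite{CF} extends the Killing fields of the cone by a barrier argument which requires the unknown metric to be positively curved. We use the curvature of the model instead, and construct a $1$-Lipschitz weighted harmonic map $\phi$ from $M$ to Cao's soliton. The principle that the harmonic map heat flow, coupled to Ricci flow, preserves Lipschitz bounds for nonnegatively curved targets appears in work of Lee and Tam \cite{LT}.

We then prove that $\phi$ is an isometry by integrating a divergence inequality. This step is modelled on Robinson's method in static black hole uniqueness \cite{Rob}, which Brendle \cite{Bre} applied to the Bryant soliton. In those settings the model has umbilic level sets. Cao's soliton does not, so Bochner's formula for $f$ alone is not sharp. We recover the missing term from the pull-back of the contact form under $\phi$, and we absorb the resulting errors with a lower bound for the areas of the level sets of $f$.

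Section \ref{sec:prelim} describes the model. Section \ref{sec:asymp} constructs $\phi$ and determines its behavior at infinity. Section \ref{sec:div} contains the divergence inequality, which is integrated in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq 3$ and $(M,g,f)$ is as in Theorem \ref{thm:main}.

\subsection{Soliton identities}
Put $\Delta_f=\Delta+\nabla_{\nabla f}$ and $\Div_fV=e^{-f}\Div(e^fV)$, and let $Q=|\nabla f|^2$. After adding a constant to $f$, Hamilton's identity and Bochner's formula give
\begin{equation}\label{eq:ids}
\Delta_ff=\Delta f+Q=f,\qquad \Delta_fQ=Q+2|\nabla^2f|^2 .
\end{equation}
The function $f-Q=\Delta f=R+n$ tends to $n$ at infinity and satisfies $\Delta_f(f-Q)\leq f-Q$. It therefore has no negative minimum, and so $Q\leq f$.

\subsection{Cao's solitons}
Set $f_0=n/\alpha$ and
\[
G(y)=y+(f_0-n)\,y\int_0^1(1-x)^{n-1}e^{-xy}\,dx\qquad(y\geq0).
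\]
This function solves
\begin{equation}\label{eq:ode}
G'+(n-1)G/y+G=y+f_0 .
\end{equation}
Cao's soliton $(N,h,F)$ is $\C^n$ with
\[
h=\frac{dy^2}{G}+4\alpha^2G\,\eta^2+4\alpha y\,g_T,\qquad F=y+f_0,
\]
the origin being $\{y=0\}$. The potential $F$ is normalized as in \eqref{eq:ids}. The metric $h$ is complete and K\"ahler, is asymptotic to $g_\alpha$, and has nonnegative sectional curvature \cite{Cao,CZ}.

Let $X=\nabla F$, so that $|X|^2=G$. Away from the origin put $E_1=X/\sqrt G$ and $E_2=JE_1$. A subscript $\perp$ denotes the component orthogonal to $E_1$ and $E_2$. The Hessian $H=\nabla^2F$ has eigenvalue $G'/2$ on $E_1,E_2$ and $G/(2y)$ on their complement. The field $\sqrt G E_2$ is Killing. If $\omega$ is the K\"ahler form, then
\begin{equation}\label{eq:dE}
dE_2^\flat=\frac{G'}{2\sqrt G}\,E_1^\flat\wedge E_2^\flat+\frac{\sqrt G}{y}\,\omega_\perp .
\end{equation}
The level sets of $y$ have area $\mathcal A(y)=\mathrm{const}\cdot\sqrt G\,y^{n-1}$.

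Let $\bar x_j(y)$ be the mean of $x$ for the measure $x^{j-1}(1-x)^{n-1}e^{-xy}dx$ on $[0,1]$. We will use the following functions of $y$:
\[
\eps=\frac1{2y}-\frac{G'}{2G},\qquad \tau=\bar x_2,\qquad
\ell=\frac{G'}G=\frac1y-2\eps,\qquad
\Phi=\frac{y+f_0}{G}=1+\frac ny-2\eps .
\]

\begin{lemma}\label{lem:model}
The function $G$ is concave and $G'\geq1$. The functions $\eps$ and $\tau$ are positive and decreasing, with $2\eps\leq\tau$, $\eps'=-\eps(\tau-2\eps)$ and $2\eps(0)=\frac{1-\alpha}{n+1}$. Moreover
\[
2\eps\leq\min\Big\{\frac1{n+1+\frac{ny}{n+2}},\frac1{y+2}\Big\},\quad
\tau\leq\min\Big\{\frac2{n+2+\frac{ny}{n+3}},\frac2{y+2}\Big\},\quad
\frac{|G''|}{G'}\leq\min\Big\{\frac12,\frac2y\Big\}.
\]
In particular $\eps\leq\frac18$, $\tau\leq\frac25$ and $y\Phi\geq3+\frac34y$.
\end{lemma}

\begin{proof}
The function $G/y$ is the Laplace transform of $\delta_0+(f_0-n)(1-x)^{n-1}dx$. Weight this measure by $e^{-xy}$ and normalize it. Its first two moments are then $2\eps$ and $2\eps\tau$. This gives $2\eps\leq\bar x_1\leq\tau$, the formula for $\eps'$, and the value of $\eps(0)$. The derivative $\tau'$ is minus a variance.

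Integrating the $x$-derivatives of $x^j(1-x)^ne^{-xy}$ and $x^j(1-x)^{n-1}e^{-xy}$ yields
\[
j=(n+j)\bar x_j+y\bar x_j(1-\bar x_{j+1}),\qquad j\geq(y+n-1)\bar x_j .
\]
The first relation shows that $\bar x_j\leq j/(n+j)$ for all $j$. Inserting this bound for $\bar x_{j+1}$ proves the estimates for $\eps$ and $\tau$. Finally,
\[
G'=1+(f_0-n)(n-1)\int_0^1x(1-x)^{n-2}e^{-xy}dx,
\]
so $-G''/G'$ lies between $0$ and the mean $\bar x_2$ formed with $n-1$ in place of $n$.
\end{proof}

\section{Refined Asymptotics and a Harmonic Contraction}\label{sec:asymp}

Let $\psi_t$ be the flow of $-\nabla f/t$ with $\psi_1=\mathrm{id}$, so that $g(t)=t\psi_t^*g$ is a Ricci flow. Define $\psi^N_t$ and $h(t)$ in the same way. We first identify the ends of $M$ and $N$ compatibly with these flows. The argument is standard; compare \cite{ChD,CDS}.

\begin{lemma}\label{lem:end}
The function $f$ is proper and its large level sets are connected. There is a $C^2$ diffeomorphism $\Psi$ between neighborhoods of infinity in $M$ and $N$ such that
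\[
d\Psi(\nabla f)=X,\qquad F\circ\Psi-f=O(1),\qquad |\Psi^*h-g|+|\nabla d\Psi|=O(1/f).
\]
\end{lemma}

\begin{proof}
Integrating \eqref{eq:soliton} along minimizing geodesics gives $f=(1+o(1))r^2/4$. Also $Q=f+O(1)$. Hence for large $L$ the set $E=\{f\geq L\}$ is a product, and $\{f=L\}$ is connected because $M$ has one end.

We have $\partial_t(tf\circ\psi_t)=(R+n)\circ\psi_t$, so $tf\circ\psi_t=f+O(1)$ for $0<t\leq1$. Together with Shi's estimates, this shows that on $E$
\[
|\Rm_{g(t)}|\leq C/f,\qquad |\nabla\Rm_{g(t)}|\leq C/(f\sqrt t).
\]
Thus $g(t)$ converges in $C^1$ as $t\to0$ to a metric $\bar g$ on $E$, and $|\bar g-g|+|\nabla\bar g|=O(1/f)$. The $g(t)$-gradient of $tf\circ\psi_t$ is $\nabla f$ for every $t$. So these functions converge to a function $\bar f=f+O(1)$ whose $\bar g$-gradient is $\nabla f$.

Compose $\Theta^{-1}\circ\psi_t$ with the dilation $r\mapsto\sqrt t\,r$. The resulting embeddings pull $g_\alpha$ back to $(1+o(1))g(t)$, and $r^2/4$ back to $(1+o(1))\bar f$. A subsequence converges to a local isometry $\Psi_M$ from $(E,\bar g)$ to the cone with $\Psi_M^*(r^2/4)=\bar f$. An isometry between $C^1$ metrics is $C^2$ \cite{CH}, and $d\Psi_M(\nabla f)=\frac r2\partial_r$. On each large level set of $\bar f$, the map $\Psi_M$ is a covering of the sphere, hence a diffeomorphism. Construct $\Psi_N$ in the same way and put $\Psi=\Psi_N^{-1}\circ\Psi_M$.
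\end{proof}

For a map $\phi:M\to N$ we write $A=d\phi$ and $k=I-AA^*$. Thus $k$ is a symmetric endomorphism of $\phi^*TN$, and $\phi$ is $1$-Lipschitz exactly when $k\geq0$. Define $K$ by $K_{ab}=\Rm^N_{acbd}k_{cd}$, with the sign for which $k=I$ gives $K=\Ric^N$. Since $N$ has nonnegative sectional curvature, $k\geq0$ implies $K\geq0$.

\begin{proposition}\label{prop:map}
There is a smooth $1$-Lipschitz map $\phi:M\to N$ such that
\begin{equation}\label{eq:harm}
\Delta\phi+d\phi(\nabla f)=X\circ\phi .
\end{equation}
All covariant derivatives of $d\phi$ are bounded, and $\phi$ is at bounded distance from $\Psi$.
\end{proposition}

\begin{proof}
Let $\rho$ be the distance from the origin in $N$. For large $L$, choose a smooth function $\chi(\rho)$ which vanishes for $\rho\leq L$ and satisfies $0\leq\chi'\leq1-\rho^{-3/2}$ for $\rho\geq L$, with equality on the right for $\rho\geq2L$. The radial map $\rho\mapsto\chi(\rho)$ has bounded displacement. Since $\sqrt y$ and $\sqrt G$ grow linearly in $\rho$, its dilatation is at most $1-\rho^{-3/2}$ for $\rho\geq L$.

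Smooth $\Psi$ at unit scale, which changes it by $O(1/f)$ in $C^1$. Compose the result with the radial map and extend by a constant. We obtain a $1$-Lipschitz map $\phi_0:M\to N$ with bounded derivatives, at bounded distance from $\Psi$. The field $\Delta\phi_0+d\phi_0(\nabla f)-X\circ\phi_0$ is bounded.

Starting from $\phi_0$, solve
\[
\partial_\theta\phi=\Delta\phi+d\phi(\nabla f)-X\circ\phi .
\]
With $t=e^\theta$, this says that $(\psi_t^N)^{-1}\circ\phi\circ\psi_t$ is a harmonic map heat flow from $g(t)$ to $h(t)$. Both flows have bounded geometry on compact subintervals of $(0,\infty)$. By standard parabolic theory, a solution with bounded spatial derivatives exists for as long as $|A|$ stays bounded. Let $Z=\partial_\theta\phi$. Commuting derivatives and using \eqref{eq:soliton} on both manifolds, we get
\[
(\nabla_\theta-\Delta_f)A=-KA,\qquad(\nabla_\theta-\Delta_f)Z=-(K+\tfrac12)Z .
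\]
Consequently
\begin{equation}\label{eq:k}
(\nabla_\theta-\Delta_f)k=2\sum_i\nabla_iA\,(\nabla_iA)^*+K(I-k)+(I-k)K .
\end{equation}

Let $\zeta$ be the negative part of the least eigenvalue of $k$. Then $K\geq-C\zeta$, so \eqref{eq:k} gives $(\partial_\theta-\Delta_f)\zeta\leq C\zeta$ in the barrier sense. The maximum principle applies to functions of growth $o(f)$, since $e^{C\theta}f$ is a barrier. Hence $\zeta=0$, and the solution stays $1$-Lipschitz and exists for all time.

Now $K\geq0$, and the same maximum principle gives $|Z|\leq Ce^{-\theta/2}$. So the solution converges to a map at bounded distance from $\phi_0$. Interior estimates on the time intervals $[t/2,t]$ bound all derivatives uniformly, and the limit solves \eqref{eq:harm}.
\end{proof}

From now on we regard $y=F\circ\phi-f_0$ as a function on $M$, and we put
\[
s=f-f_0,\qquad w=y-s .
\]
By \eqref{eq:ids} and \eqref{eq:harm},
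\begin{equation}\label{eq:w}
\Delta_fw=w-\langle H,k\rangle .
\end{equation}
Expanders with a common cone are known to approach each other at a Gaussian rate; see \cite{DS}. We need a rough form of this fact in the present gauge.

\begin{lemma}\label{lem:decay}
We have $w\geq0$. For every $\beta<1$, the quantities $k$, $\nabla k$, $w$, $\nabla w$ and $\nabla^2w$ are $O(e^{-\beta f})$.
\end{lemma}

\begin{proof}
Since $w=O(\sqrt f)$, the function $w+\delta f$ attains a minimum for each $\delta>0$. By \eqref{eq:w} this minimum is nonnegative. Hence $w\geq0$.

Next we show that $k\to0$ at infinity. For $0<t\leq1$, the maps $(\psi_t^N)^{-1}\circ\phi\circ\psi_t$ form a $1$-Lipschitz harmonic map heat flow. On the end of $M$ they lie within distance $C\sqrt t$ of $\Psi$, because $\Psi$ intertwines the two flows. Pass to a pointed limit along any sequence $x_i\to\infty$. The metrics become Euclidean and $\Psi$ becomes a linear isometry. The maps converge to a solution of the heat equation within $C\sqrt t$ of this isometry, and hence equal to it. As $\nabla d\phi$ is bounded, $k(x_i)\to0$.

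Since $\nabla d\phi$ is symmetric, the formula for Christoffel symbols gives $|\nabla A|\leq C|\nabla k|$ where $k$ is small. So $|\Delta_fk|\leq C|\nabla k|^2+C|k|/f$ near infinity, by \eqref{eq:k}. For fixed $\delta\in(0,1)$, Kato's inequality then gives
\[
(\Delta_f+C/f)|k|^{1+\delta}\geq0
\]
outside a compact set. The functions $e^{-(1-\delta)f}$ and $1+C'/f$, with $C'$ large, are positive supersolutions of this operator near infinity. Comparing with a large multiple of the first plus an arbitrarily small multiple of the second, we obtain $|k|^{1+\delta}\leq Ce^{-(1-\delta)f}$. This is the estimate for $k$.

The estimate for $w$ follows from \eqref{eq:w} by comparison with $Ce^{-\beta f}+\delta f$. All derivatives of $k$ and $w$ grow at most polynomially, so interpolation on unit balls gives the remaining estimates.
\end{proof}

\section{A Divergence Inequality}\label{sec:div}

In this section $G,\eps,\tau,\ell,\Phi$ are evaluated at $s>0$ unless another argument is displayed. Define
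\[
\mu_1=\frac{n-1}{n^2}-\frac{4\eps}n+2\eps',\qquad
\mu=\mu_1-\Big(2-\frac1n\Big)\eps^2,\qquad m=\mu_1+\eps\ell,
\]
and
\[
u(s)=\int_s^\infty m(\sigma)\,e^{-(1+\frac1n)(\sigma-s)}\Big(\frac s\sigma\Big)^{n-1}d\sigma,\qquad
\Gamma=\frac{2\Phi u-m}{\eps}.
\]
The function $u$ is bounded and satisfies
\begin{equation}\label{eq:u}
u'+(\ell-\tfrac1n)u=\Phi u-m .
\end{equation}
Let $s_3=9$, and let $s_n=6$ for $n\geq4$.

\begin{lemma}\label{lem:Gamma}
The following estimates hold.
\begin{enumerate}
\item If $s\leq\frac32$, then $\Gamma\geq\frac1s-\frac{31}{28}+\frac{49}{68}s$.
\item If $s\geq\frac32$, then $\Gamma\geq\frac13+\frac19\min\{s,s_n\}$.
\item We have $\mu\geq0$ unless $n=3$ and $s<\frac14$. In that case $\mu/\eps\geq-\frac1{15}(1-4s)$.
\end{enumerate}
In particular $\Gamma>\frac13+\frac1{4s}$ for all $s>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:model},
\[
\frac{\mu_1}\eps=\frac{n-1}{n^2\eps}-\frac4n-2\tau+4\eps .
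\]
In the range allowed by that lemma, both this expression and $\mu_1$ are decreasing functions of $\eps$ and of $\tau$. Thus $\mu_1$ increases with $s$, and we may insert the upper bounds for $\eps$ and $\tau$. For $n=3$ this gives
\[
\frac{\mu_1}\eps\geq\frac49+\frac{4s}{15}-\frac8{10+s}+\frac{10}{20+3s}\geq\frac{13}{90}+\frac{4s}{15}.
\]
For $n\geq4$ we drop the term $4\eps$ and get
\[
\frac{\mu_1}\eps\geq2-\frac2{n^2}-\frac4n-\frac4{n+2}+\frac{2(n-1)s}{n(n+2)} .
\]
The right side is at least $\frac5{24}$ at $s=0$ and at least $\frac{41}{24}$ at $s=6$. Now $(2-\frac1n)\eps$ is at most $\frac5{24}$ for $n=3$ and at most $\frac15$ for $n\geq4$, so (3) follows. We also see that $\mu_1>0$, and that
\begin{equation}\label{eq:mu1}
\mu_1/\eps\geq\tfrac17+\tfrac s4\qquad\text{if $n=3$ or $s\leq6$.}
\end{equation}

Let $L$ be an upper bound for $\tau+|G''|/G'$ on $[s,\infty)$. For $\sigma\geq s$ we have
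\[
(s/\sigma)^{n-1}\geq e^{-(n-1)(\sigma-s)/s},\qquad
(\eps\ell)(\sigma)\geq(\eps\ell)(s)\,e^{-(1/s+L)(\sigma-s)} .
\]
Therefore $\Gamma\geq\varrho_0\,\mu_1/\eps+\varrho_1\ell$, where
\[
\varrho_0=\frac{2\Phi}{1+\frac1n+\frac{n-1}s}-1=1-\frac{\frac{2s}n+4\eps s-2}{(1+\frac1n)s+n-1},\qquad
\varrho_1=\frac{n+(1-\frac1n-L-4\eps)s}{n+(1+\frac1n+L)s}.
\]
For $s\leq4$ take $L=\frac9{10}$, which gives $\varrho_1\geq\frac{4-s}{4+3s}$. For $s\geq4$ take $L=\frac4s$, which gives $\varrho_1\geq0$ because $\frac23-\frac1s-\frac2{s+2}>0$.

If $s\leq\frac32$, then $\varrho_0\geq1$. Since $\ell\geq\frac1s-\frac14$, we obtain
\[
\Gamma\geq\frac17+\frac s4+\frac{(4-s)^2}{4s(4+3s)}=\frac1s-\frac{31}{28}+\frac s4+\frac{4s}{4+3s},
\]
which implies (1).

Suppose $s\geq\frac32$. We have $4\eps s\leq\frac{2s}{s+2}\leq\frac{8+s}9$. If $n=3$ or $s\leq6$, then $(1+\frac1n)s+n-1\geq\frac43s+2$, and so \eqref{eq:mu1} gives
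\[
\Gamma\geq\Big(\frac17+\frac s4\Big)\frac{5s+28}{12s+18}.
\]
The right side is increasing. It exceeds $\frac13+\frac s9$ on $[\frac32,9]$, because $-\frac{s^2}{12}+\frac{12s}7-2>0$ there. Finally, if $n\geq4$ and $s\geq6$, then $\varrho_0\geq\frac{n-1}{n+1}\geq\frac35$ and $\Gamma\geq\frac35\cdot\frac{41}{24}>1$. This proves (2).

The last assertion follows from (1), (2) and $2\sqrt{\frac34\cdot\frac{49}{68}}>\frac{31}{28}+\frac13$.
\end{proof}

On the open set $\{s>0\}\subset M$ we have $y\geq s>0$, so $\phi$ avoids the origin there. On this set define
\begin{gather*}
a=A^*E_2,\qquad \kappa=1-|a|^2=\langle kE_2,E_2\rangle,\qquad P=G-Q,\\
q=(s/y)^4,\qquad B=\tfrac12(1+q),\qquad z=e^{-s/n}.
\end{gather*}
Our vector field is $V=V_1+V_2+V_3$, where
\begin{gather*}
V_1=-z\Big(\nabla P+\Big(\frac1n+2\eps\Big)P\,\nabla f\Big),\\
V_2=4z\eps GB\Big(\langle a,\nabla f\rangle a+\frac\kappa2\nabla f\Big),\qquad
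V_3=2zGu\,\nabla f .
\end{gather*}
To state the inequality, write
\[
t=\frac QG,\qquad \frac{A\nabla f}{\sqrt G}=v_1E_1+v_2E_2+v_\perp,\qquad p=v_2^2+|v_\perp|^2,\qquad
Y=\Big(\frac sy\Big)^{n-1}\sqrt{t-p}.
\]
Since $Q\leq f$ and $A$ is a contraction, $v_1^2+p\leq t\leq\Phi$ and $0\leq\kappa\leq1$.

\begin{proposition}\label{prop:div}
On $\{s>0\}$ we have $\Div_fV\geq2z\eps G^2\,\Gamma\,Y$. The inequality is strict wherever $y>s$.
\end{proposition}

\begin{proof}
Put $\delta=1-B(1-\kappa)\in[0,1]$.

\emph{Step 1: the field $V_1$.} By \eqref{eq:ids},
\begin{align*}
z^{-1}\Div_fV_1={}&2|\nabla^2f|^2+4\eps\nabla^2f(\nabla f,\nabla f)+(1-G''-2\eps G')Q-G'f\\
&-\Big(\frac1n+2\eps\Big)fP+\Big(\frac1{n^2}+\frac{2\eps}n-2\eps'\Big)PQ .
\end{align*}
Consider the tensor
\[
S=\nabla^2f+\eps\,df\otimes df+\eps GB\,a^\flat\otimes a^\flat ,
\]
which is pure trace on the model. We have $\tr S=nG/s+(1-\eps)P-\eps G\delta$ and $2|S|^2\geq(\tr S)^2/n$. Hence
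\begin{multline*}
2|\nabla^2f|^2+4\eps\nabla^2f(\nabla f,\nabla f)+4\eps GB\,\nabla^2f(a,a)\\
\geq\frac{(\tr S)^2}n-2\eps^2Q^2-2\eps^2G^2(1-\delta)^2-4\eps^2GB\langle a,\nabla f\rangle^2 .
\end{multline*}
Substitute $Q=G-P$, $f=G\Phi$, $G'=G\ell$, and the derivative $G''=1-G'+2(n-1)\eps G/s$ of \eqref{eq:ode}. Collecting powers of $P$ and $\delta$, we find
\begin{align*}
z^{-1}\Div_fV_1\geq{}&-4\eps GB\,\nabla^2f(a,a)+2\eps GG'(t-\delta)-\mu_1GP+\mu P^2\\
&-\frac2n(1-\eps)\eps GP\delta-\Big(2-\frac1n\Big)\eps^2G^2\delta^2-4\eps^2GB\langle a,\nabla f\rangle^2 .
\end{align*}
Since $P=G(1-t)$ and $\langle a,\nabla f\rangle=\sqrt G\,v_2$, it follows that
\begin{equation}\label{eq:V1}
\begin{split}
\frac{\Div_fV_1}{z\eps G^2}\geq{}&-\frac{4B}G\nabla^2f(a,a)+2\ell(t-\delta)+\frac{\mu_1}\eps(t-1)+\frac\mu\eps(1-t)^2\\
&-\frac2n(1-t)_+\delta-2\eps\delta^2-4\eps Bv_2^2 .
\end{split}
\end{equation}

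\emph{Step 2: the field $V_2$.} Let $b=A^*E_1$. By \eqref{eq:harm} and the Killing equation,
\[
\Div_fa=-\frac{G'(y)}{2\sqrt{G(y)}}\langle a,b\rangle .
\]
The form $da^\flat$ is the pull-back of \eqref{eq:dE}. Therefore
\begin{align*}
\Div_f\Big(&\langle a,\nabla f\rangle a+\frac\kappa2\nabla f\Big)
=\nabla^2f(a,a)+da^\flat(a,\nabla f)+\langle a,\nabla f\rangle\Div_fa+\frac{\kappa f}2\\
&=\nabla^2f(a,a)-\frac{G'(y)}{2\sqrt{G(y)}}|a|^2\langle b,\nabla f\rangle+\frac{\sqrt{G(y)}}y\,\omega_\perp(Aa,A\nabla f)+\frac{\kappa f}2 .
\end{align*}
Note that no second derivative of $\phi$ remains. As $(\eps G)'=(\frac1s-\tau)\eps G$ and $\nabla y=\sqrt{G(y)}\,b$, we also have
\[
\frac{\nabla(z\eps GB)}{z\eps G}=\Big(B\Big(\frac1s-\tau-\frac1n\Big)+\frac{2q}s\Big)\nabla f-2q\frac{\sqrt{G(y)}}y\,b .
\]
The functions $G'/\sqrt G$ and $\sqrt G/y$ are decreasing, so their values at $y$ are bounded by their values at $s$. Furthermore $Aa=E_2-kE_2$ and $k^2\leq k$, which gives
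\[
\langle a,b\rangle^2+|(Aa)_\perp|^2\leq|kE_2|^2\leq\kappa .
\]
By the Cauchy--Schwarz inequality we conclude that
\begin{equation}\label{eq:V2}
\begin{split}
\frac{\Div_fV_2}{z\eps G^2}\geq{}&\frac{4B}G\nabla^2f(a,a)-2\ell(1-\delta)|v_1|+2B\Phi\kappa-\frac{4q}s\kappa\sqrt t\\
&+\Big(B\Big(\frac1s-\tau-\frac1n\Big)+\frac{2q}s\Big)(4v_2^2+2\kappa t)-\frac4s\sqrt\kappa\,\sqrt{B^2|v_\perp|^2+4q^2v_2^2}.
\end{split}
\end{equation}

\emph{Step 3: reduction to an algebraic inequality.} By \eqref{eq:u},
\[
\frac{\Div_fV_3}{z\eps G^2}=\Gamma(1+t)-\frac m\eps(t-1).
\]
Add this to \eqref{eq:V1} and \eqref{eq:V2}. The Hessian terms cancel. From $2(1-\delta)|v_1|\leq(1-\delta)^2+t-p$ we get
\[
2\ell\big(t-\delta-(1-\delta)|v_1|\big)\geq\ell(t-1)+\ell(p-\delta^2).
\]
The terms $(\mu_1/\eps+\ell-m/\eps)(t-1)$ cancel as well. Setting $c=\frac1n+\eps+\tau-\frac1s$, we arrive at
\begin{equation}\label{eq:sum}
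\frac{\Div_fV}{z\eps G^2}-2\Gamma Y\geq\Gamma(1+t-2Y)+\frac\mu\eps(1-t)^2+\mathcal E,
\end{equation}
where
\begin{align*}
\mathcal E={}&\ell p-\frac{\delta^2}s-\frac2n(1-t)_+\delta
+2\kappa\Big(B\Phi+Bt\Big(\frac1s-\tau-\frac1n\Big)+\frac{2q}s(t-\sqrt t)\Big)\\
&-4\Big(Bc-\frac{2q}s\Big)v_2^2-\frac4s\sqrt\kappa\,\sqrt{B^2|v_\perp|^2+4q^2v_2^2}.
\end{align*}
Since $n\geq3$, we have $(s/y)^{2n-2}\leq q$, and thus
\[
1+t-2Y\geq1-q+p,\qquad 1+t-2Y\geq(1-\sqrt t)^2 .
\]

Put $\Gamma_*=\frac35\Gamma$ if $n=3$ and $s<\frac14$, and $\Gamma_*=\Gamma$ otherwise. In the first case Lemma \ref{lem:Gamma} gives $s\Gamma\geq\frac7{10}$, while $s(1+\sqrt t)^2\leq\frac43s\Phi+4s\leq4+\frac{16}3s$. So in that case
\[
-\frac\mu\eps(1-t)^2\leq\frac4{15s}(1-\sqrt t)^2\leq\frac25\Gamma(1-\sqrt t)^2 .
\]
In both cases, therefore, the right side of \eqref{eq:sum} is at least
\[
\mathcal F(q)=\Gamma_*(1-q+p)+\mathcal E,
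\]
and in both cases
\begin{equation}\label{eq:Gstar}
\Gamma_*>\frac13+\frac1{4s}.
\end{equation}
For fixed $s,t,v,\kappa$, the quantities $B$ and $\delta$ are affine in $q$, so $\mathcal F$ is concave on $[0,1]$. It suffices to show that $\mathcal F(1)\geq0$ and $\mathcal F(0)>0$.

\emph{Step 4: the endpoint $q=1$.} Here $B=1$ and $\delta^2\leq\delta=\kappa$. Hence
\[
\mathcal F(1)\geq(\Gamma_*+\ell)p+2\Lambda_1\kappa-4\Big(c-\frac2s\Big)v_2^2-\frac4s\sqrt\kappa\,\sqrt{|v_\perp|^2+4v_2^2},
\]
where
\[
\Lambda_1=\Phi+t\Big(\frac1s-\tau-\frac1n\Big)+\frac2s(t-\sqrt t)-\frac{(1-t)_+}n-\frac1{2s}.
\]
We claim that $s\Lambda_1\geq2+\frac s4$. For $t\leq1$, the bound $\tau s\leq\frac{2s}{s+2}$ gives
\[
s\Lambda_1=s\Phi-\frac sn-\frac12+(3-\tau s)t-2\sqrt t\geq\frac52+\frac{5s}{12}-\frac{s+2}{s+6}\geq2+\frac s4 .
\]
For $1\leq t\leq\Phi$, use $2(t-\sqrt t)\geq t-1$. The resulting lower bound for $s\Lambda_1$ is affine in $t$ and exact at $t=1$. At $t=\Phi$ it equals
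\[
\Big(1-\frac1n\Big)s\Phi+(2-\tau s)\Phi-\frac32\geq\frac12+\frac s2+\frac3s\geq2+\frac s4 .
\]
This proves the claim. Completing the square in $\sqrt\kappa$ now yields
\[
\mathcal F(1)\geq\Big(\Gamma_*+\ell-\frac8{s(s+8)}\Big)|v_\perp|^2+\Big(\Gamma_*+\ell-4c+\frac8s-\frac{32}{s(s+8)}\Big)v_2^2 .
\]
The first coefficient is at least $\Gamma_*-2\eps>0$. Since $6\eps+4\tau\leq\frac{11}{s+2}$, the second is at least
\[
\Gamma_*-\frac4n+\frac{2s^2+10s+144}{s(s+2)(s+8)} .
\]
For $s\leq\frac32$ the last fraction exceeds $\frac43$. For $s\geq s_n$ we have $\Gamma_*\geq\frac4n$. For $\frac32\leq s\leq s_n$, Lemma \ref{lem:Gamma}(2) bounds the expression below by
\[
\frac s9-1+\frac{2s^2+10s+144}{s(s+2)(s+8)}=\frac{(s^2-28)^2+s^3-54s+512}{9s(s+2)(s+8)}>0 .
\]
Thus $\mathcal F(1)\geq0$.

\emph{Step 5: the endpoint $q=0$.} Here $B=\frac12$, $\delta=\frac12(1+\kappa)$ and $\delta^2\leq\frac14(1+3\kappa)$. Hence
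\[
\mathcal F(0)\geq\Gamma_*(1+p)+\ell p-\frac1{4s}-\frac{(1-t)_+}n+\Lambda_0\kappa-2cv_2^2-\frac2s\sqrt\kappa\,|v_\perp|,
\]
where $\Lambda_0=\Lambda_1-\frac2s(t-\sqrt t)-\frac1{4s}$.

We claim that $s\Lambda_0\geq1$. For $t\leq1$ this follows from Step 4. For $t\geq1$ the function $s\Lambda_0$ is affine in $t$, and at $t=\Phi$ it equals $s\Phi(1+\frac1s-\tau-\frac1n)-\frac34$. The factor in parentheses is at least $\frac23$ for $s\leq2$ and at least $\frac12$ for $s\geq2$. Since $s\Phi\geq3+\frac34s$, the claim follows.

Completing the square and using \eqref{eq:Gstar} and $p\leq t$, we obtain
\[
\mathcal F(0)>\frac13-\frac{(1-t)_+}3-(\nu-\Gamma_*)_+\,t,\qquad
\nu=\frac2n+4\eps+2\tau-\frac3s .
\]
Here we discarded the term $(\Gamma_*-2\eps)|v_\perp|^2\geq0$. If $s\leq\frac32$, then $\nu<0$. If $s\geq6$, then $\nu\leq\frac23+\frac6{s+2}-\frac3s<1\leq\Gamma_*$. On $[\frac32,6]$, Lemma \ref{lem:model} and convexity give
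\[
4\eps+2\tau\leq\frac{10}{20+3s}+\frac8{10+s}\leq\frac{13}{10}-\frac{4s}{45},
\]
and so
\[
\nu-\Gamma_*\leq\Big(\frac2n-\frac23\Big)+\frac{49}{30}-\frac3s-\frac s5<\Big(\frac2n-\frac23\Big)+\frac19 .
\]
Thus $\nu>\Gamma_*$ can occur only when $n=3$ and $s\geq\frac32$. In that case $\nu-\Gamma_*<\frac19$ and $t\leq\Phi\leq3$. It follows that $\mathcal F(0)>0$ in all cases.
\end{proof}

The region $\{s<0\}$ has no counterpart in the model. The next lemma shows that its contribution has the right sign. For a regular value $\sigma>0$ of $s$, put
\[
\mathcal I(\sigma)=\int_{\{s=\sigma\}}\Big\langle V,\frac{\nabla f}{|\nabla f|}\Big\rangle e^f .
\]

\begin{lemma}\label{lem:inner}
We have $\liminf\mathcal I(\sigma)\geq0$ as $\sigma\to0$ through regular values.
\end{lemma}

\begin{proof}
Let
\[
c_0=\frac1{n+1}\Big(2-\frac{n-1}{f_0}\Big)=\frac1n+\frac{n-1}n\,2\eps(0),\qquad
V_0=e^{-c_0s}\Big(\nabla Q+c_0Q\nabla f-\frac fn\nabla f\Big).
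\]
By \eqref{eq:ids} and $2|\nabla^2f|^2\geq(f-Q)^2/n$,
\[
\Div_fV_0\geq e^{-c_0s}Q\Big(\Big(1-\frac1n\Big)\Big(1-\frac f{f_0}\Big)+\Big(\frac1n-c_0^2\Big)Q\Big).
\]
Since $c_0^2\leq4/(n+1)^2\leq1/n$, the right side is at least $-C\sigma$ on the compact set $\{s\leq\sigma\}$. So the weighted flux of $V_0$ through $\{s=\sigma\}$ is at least $-C\sigma$. As $G'(0)=f_0/n$, on this level set we have
\[
V-V_0=\Big(\frac1n+2\eps(0)-c_0\Big)Q\,\nabla f+O(\sigma|\nabla f|).
\]
The first term has nonnegative flux. The flux of the second tends to zero, because $\int_{\{s=\sigma\}}|\nabla f|=\int_{\{s\leq\sigma\}}\Delta f$ is bounded.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a regular value $\sigma>0$ of $s$, let $\pi_\sigma$ be the restriction of $\phi$ to $\{s=\sigma\}$, followed by radial projection onto the sphere $\{F=f_0+\sigma\}$ in $N$. For large $\sigma$, Lemma \ref{lem:decay} shows that $\pi_\sigma$ has Jacobian $1+O(e^{-\beta\sigma})$ for every $\beta<1$. It is then a covering with connected domain, hence a diffeomorphism. Since $\phi$ avoids the origin on $\{s>0\}$, cobordism invariance shows that every $\pi_\sigma$ has degree one modulo two. In particular every $\pi_\sigma$ is surjective.

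Let $\Pi$ be the orthogonal projection onto $E_1^\perp$, let $\mathbf n=\nabla f/|\nabla f|$, and let $T$ be the restriction of $\Pi A$ to $\mathbf n^\perp$. Then
\[
TT^*\leq I-\Pi A\mathbf n\otimes\Pi A\mathbf n,\qquad|\Pi A\mathbf n|^2=p/t .
\]
Radial projection multiplies areas by $\mathcal A(s)/\mathcal A(y)\leq(s/y)^{n-1}$. So the Jacobian of $\pi_\sigma$ is at most $Y/\sqrt t$, and surjectivity gives
\begin{equation}\label{eq:area}
\int_{\{s=\sigma\}}\frac Y{|\nabla f|}\geq\frac{\mathcal A(\sigma)}{\sqrt{G(\sigma)}} .
\end{equation}

Let $\mathcal I_N(s)=2zGu\,e^{s+f_0}\sqrt G\,\mathcal A$, which is the weighted flux of $V_3$ on the model. It tends to zero as $s\to0$. By \eqref{eq:u},
\[
\mathcal I_N'=2z\eps G^2\,\Gamma\,e^{s+f_0}\mathcal A/\sqrt G .
\]
For regular values $0<\sigma_0<\sigma_1$, the divergence theorem, the coarea formula and \eqref{eq:area} now give
\begin{equation}\label{eq:integrated}
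\int_{\{\sigma_0<s<\sigma_1\}}\big(\Div_fV-2z\eps G^2\Gamma Y\big)e^f
\leq(\mathcal I-\mathcal I_N)(\sigma_1)-(\mathcal I-\mathcal I_N)(\sigma_0).
\end{equation}

We have $\nabla f=A^*X-\nabla w$. By Lemma \ref{lem:decay}, the quantities $P$, $\nabla P$, $\kappa$ and $\langle a,\nabla f\rangle$ are therefore $O(e^{-\beta s})$ for every $\beta<1$. The same is true of the difference between the area of a level set of $s$ and $\mathcal A(s)$. The weight $ze^f$ is a constant multiple of $e^{(1-1/n)s}$, and all other factors grow polynomially. Taking $\beta>1-\frac1n$, we see that $(\mathcal I-\mathcal I_N)(\sigma_1)\to0$ as $\sigma_1\to\infty$.

Let $\sigma_1\to\infty$ and $\sigma_0\to0$ in \eqref{eq:integrated}. By Lemma \ref{lem:inner}, the integral over $\{s>0\}$ is nonpositive. By Proposition \ref{prop:div}, its integrand is nonnegative, and is positive wherever $w>0$. Hence $w=0$ on $\{s>0\}$.

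Since $w\geq0$ and $\Delta_fw\leq w$, the strong maximum principle gives $w\equiv0$. Then \eqref{eq:w} shows that $\langle H,k\rangle=0$. As $H>0$ and $k\geq0$, this forces $k\equiv0$. So $\phi$ is a local isometry from the complete manifold $M$ to the simply connected manifold $N$. It is therefore an isometry, and $f=F\circ\phi$.
\end{proof}

\section{Further discussion}\label{sec:further}

We expect Theorem \ref{thm:main} to hold for $n=2$ as well, but we have not proved it. The construction of $\phi$ in Section \ref{sec:asymp} works unchanged in that dimension. The difficulty lies in Proposition \ref{prop:div}. For $n=2$ the inequality $(s/y)^{2n-2}\leq q$ is lost. More seriously, the coefficient $\mu(0)$ of $P^2$ tends to $-\frac{13}{72}$ as $\alpha\to0$, and our estimates cannot absorb a negative term of this size. For $n=2$, K\"ahler expanders are covered by \cite{CF,CDS}.

The divergence inequality uses the potential of $M$ in an essential way. It therefore does not decide whether every Ricci flow coming out of $g_\alpha$, self-similar or not, is the flow of Cao's soliton.

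\end{document}
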